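# Brezis's problem for mixed local–nonlocal operators, without convexity and in $C^1$ domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\Delta+(-\Delta)^s$ with $0<s<1$, or more generally let $L$ be $-\Delta$ plus any symmetric Lévy jump operator. We prove that the extremal solution of $Lu=\lambda f(u)$ in a bounded $C^1$ domain is bounded in dimensions $2\le n\le9$, for every positive, nondecreasing, superlinear $f$. This follows from a global $C^{1-n/10}$ estimate for stable solutions that is independent of $f$. For every $s$, boundedness can fail when $n\ge10$. Since $f$ need not be convex, the result is new even for the Laplacian, where it answers a question of Cabré.

## 1. Introduction

Let $n\geq 2$. Let $\nu$ be a nonnegative Borel measure on $\mathbb R^n\setminus\{0\}$, invariant under $z\mapsto -z$, with $\int\min(|z|^2,1)\,d\nu<\infty$. Set
$$L=-\Delta+N,\qquad Nu(x)=\frac12\int\big(2u(x)-u(x+z)-u(x-z)\big)\,d\nu(z).$$
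The choice $\nu=0$ gives $-\Delta$, and $d\nu=c_{n,s}|z|^{-n-2s}dz$ gives $-\Delta+(-\Delta)^s$. Writing $\delta_zu=u(\cdot+z)-u$, the bilinear form of $L$ is
$$\mathcal E(u,\varphi)=\int\nabla u\cdot\nabla\varphi\,dx+\mathcal J(u,\varphi),\qquad \mathcal J(u,\varphi)=\frac12\iint\delta_zu\,\delta_z\varphi\,dx\,d\nu(z).$$
It is continuous on $H^1(\mathbb R^n)$.

Throughout, $\Omega$ is a bounded open set, functions in $H^1_0(\Omega)$ are extended by zero, and equations are understood weakly. A bounded solution $u\in H_0^1(\Omega)$ of $Lu=f(u)$ in $\Omega$ is *stable* if
$$Q(\xi,\xi):=\mathcal E(\xi,\xi)-\int_\Omega f'(u)\xi^2\ge0\qquad\text{for all }\xi\in H^1_0(\Omega).$$

Consider the Gelfand problem
$$Lu=\lambda f(u)\ \text{ and }\ u\geq 0\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^n\setminus\Omega,\tag{1.1}$$
where
$$f\in C^1([0,\infty)),\qquad f(0)>0,\qquad f'\ge0,\qquad \lim_{t\to\infty}f(t)/t=\infty.\tag{1.2}$$
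Let $\lambda^*$ be the supremum of those $\lambda$ for which a bounded solution exists. For $0<\lambda<\lambda^*$ there is a minimal solution $u_\lambda$ (see Section 5). The *extremal solution* is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$. Brezis [2] asked, for $L=-\Delta$ and convex $f$, whether $u^*$ is bounded when $n\le9$. For $n\ge10$ it can be unbounded [10].

### Best previous results

*The Laplacian.* Cabré, Figalli, Ros-Oton and Serra [7] solved Brezis's problem in $C^3$ domains. For $n\le 9$ they bounded a Hölder norm of a stable solution by its $L^1$ norm, assuming that $f$ is nonnegative, nondecreasing and convex. Cabré [4] gave a quantitative proof for flat boundaries, and Erneta [8] reached $C^{1,1}$ domains.

Convexity of $f$ is not needed in the interior or in convex domains [7]. In general domains it has been replaced by other structural conditions by Aghajani [1] and Kumagai [11]. Cabré's 2026 survey [5, §3.5.5] lists as open whether the three hypotheses on $f$ in the boundary estimate can be relaxed. Huang, Zhou and Zou [9] recently proved interior estimates for sign-changing $f$, and they announce work on boundary regularity for local equations.

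*The fractional Laplacian.* Xiao [14] obtained the optimal dimensions in the interior and in convex domains.

*The mixed operator.* Su, Valdinoci, Wei and Zhang [13] proved that weak solutions are bounded when $f$ has at most critical Sobolev growth. To my knowledge, no estimate for stable solutions with general $f$ was known.

### New results

Call $\Omega$ *$\kappa$-flat* (in the sense of Reifenberg) if there is $R_0>0$ with the following property. For all $p\in\partial\Omega$ and $0<r\le R_0$ there is a unit vector $e$ such that
$$B_r(p)\cap\{(x-p)\cdot e>\kappa r\}\subset B_r(p)\cap\Omega\subset\{(x-p)\cdot e>-\kappa r\}.$$
A bounded $C^1$ domain is $\kappa$-flat for every $\kappa>0$.

**Theorem 1.** *Let $2\le n\le9$ and $\alpha=1-n/10$. There is $\kappa_n>0$ such that the following holds whenever $\Omega$ is $\kappa_n$-flat. Let $f\in C^1([0,\infty))$ be nonnegative and nondecreasing, and let $0\le u\in H_0^1(\Omega)\cap L^\infty(\Omega)$ be a stable solution of $Lu=f(u)$ in $\Omega$. Then*
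$$\|u\|_{C^\alpha(\mathbb R^n)}\le C\|u\|_{L^1(\Omega)},$$
*where $C$ depends only on $\Omega$ and $\nu$.*

**Theorem 2.** *Let $2\le n\le9$, let $\Omega$ be $\kappa_n$-flat, and let $f$ satisfy (1.2). Then $u^*\in H^1_0(\Omega)\cap C^{1-n/10}(\mathbb R^n)$, and $u^*$ is a bounded solution of (1.1) with $\lambda=\lambda^*$.*

**Theorem 3.** *Let $n\ge10$, $0<s<1$ and $L=-\Delta+(-\Delta)^s$. For every sufficiently small ball $\Omega$ there is a convex $f$ satisfying (1.2) for which $u^*$ is unbounded.*

Theorems 2 and 3 settle Brezis's problem for $-\Delta+(-\Delta)^s$, for all $s$. For $\nu=0$, Theorem 1 improves the global Hölder estimates of [7, 8] for the Laplacian. It removes convexity, allows $C^1$ and even some fractal boundaries, and gives a simple explicit exponent, which we do not claim is optimal.

Monotonicity, unlike convexity, cannot be dropped. The minimizer of $\frac12\mathcal E(u,u)+\frac\Lambda3\int_\Omega(1-u)_+^3$ is a stable solution for the nonnegative convex function $f(t)=\Lambda(1-t)_+^2$. It takes values in $[0,1]$ and tends to $1$ in $L^1(\Omega)$ as $\Lambda\to\infty$. So these solutions are not equicontinuous at $\partial\Omega$.

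### Method

We use the key idea of [13, §4.2]: localize, treat the nonlocal term as a lower-order perturbation of the Laplacian, and absorb it after taking a supremum over balls. This does not apply directly to the stability inequality, whose natural test functions already contain $\nabla u$. A cancellation of div–curl type, (2.7) below, removes the extra derivative.

To dispense with convexity we use the test function
$$|x|^{-\frac{n-2}2-\beta}\,(x\cdot\nabla u-\beta u).$$
For $\beta=0$ this is the test function of [7], which goes back to [6]. The additional term costs only the hypothesis $f'\ge0$, and it controls the angular derivatives. The resulting Liouville theorem gives Theorem 1 by a blow-up argument in the style of Simon [12].

## 2. The nonlocal term at small scales

Let $u\in H^1_0(\Omega)$ and $D=\operatorname{diam}\Omega$. Define
$$M(r)=\sup_{y\in\mathbb R^n}\|\nabla u\|_{L^2(B_r(y))},\qquad \omega(r)=\int\min(|z|,r)\min(|z|,2D)\,d\nu(z).$$
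By dominated convergence, $\omega(r)\to0$ as $r\to0$.

The rescaling $u\mapsto c\,u(p+\rho\,\cdot)$, with $c,\rho>0$, maps stable solutions to stable solutions. It replaces $f$ by $c\rho^2f(\cdot/c)$, the measure $\nu$ by $E\mapsto\rho^2\nu(\rho E)$, and $\omega(r)$ by $\omega(\rho r)$.

Integrating $\nabla u$ along segments gives $\|\delta_zu\|_{L^2(B_r(y))}\le|z|M(r)$. Also $|u|\le|\delta_{De_1}u|$ a.e., so $\|u\|_{L^2(B_r(y))}\le DM(r)$. Hence
$$\|\delta_zu\|_{L^2(B_r(y))}\le\min(|z|,2D)\,M(r).\tag{2.1}$$
If $\varphi\in H_0^1(B_r(y))$, then $\delta_z\varphi$ is supported in two balls of radius $r$, and $\|\delta_z\varphi\|_2\le C\min(|z|,r)\|\nabla\varphi\|_2$. Therefore
$$|\mathcal J(u,\varphi)|\le C(n)\,\omega(r)M(r)\|\nabla\varphi\|_2.\tag{2.2}$$

**Lemma 4.** *Let $n\ge2$ and $0<\alpha<1$. There is $\kappa(n,\alpha)>0$ such that, if $\Omega$ is $\kappa$-flat and $u\in H_0^1(\Omega)$ solves $Lu=g\in L^\infty(\Omega)$, then $\|u\|_{C^\alpha(\mathbb R^n)}\le C(\Omega,\nu,\alpha)\|g\|_\infty$. Moreover $u\in H^2_{\rm loc}(\Omega)$.*

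*Proof.* Fix $\beta\in(\alpha,1)$, $y\in\mathbb R^n$ and $r\le R_0$. Let $h$ be harmonic in $\Omega\cap B_r(y)$, with $u-h\in H^1_0(\Omega\cap B_r(y))$. For small $\kappa$ we have the classical decay estimate
$$\|\nabla h\|_{L^2(B_\rho(y))}\le C(\rho/r)^{\frac n2-1+\beta}\|\nabla h\|_{L^2(B_r(y))},\qquad 0<\rho\le r.\tag{2.3}$$

We recall its proof. Suppose first that $y\in\partial\Omega$. Then $|h|$ is subharmonic in $B_r(y)$ and vanishes on a fixed fraction of that ball, so
$$\sup_{B_{r/2}(y)}|h|\le Cr^{1-n/2}\|\nabla h\|_{L^2(B_r(y))}.$$
For $\rho\le r/2$, compare $|h|$ with a harmonic function in the half-ball of radius $\rho/2$ centred at $y-\kappa\rho e$. This gives
$$\sup_{B_{\theta\rho}(y)}|h|\le C(n)(\theta+\kappa)\sup_{B_\rho(y)}|h|.$$
Choose $\theta$ small with $2C(n)\theta\le\theta^\beta$, and take $\kappa\le\theta$. Iteration and Caccioppoli's inequality give (2.3). For general $y$, use the interior estimate for radii below $\operatorname{dist}(y,\partial\Omega)$, and the estimate at a nearest boundary point for larger radii.

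Test the equation with $u-h$. By (2.2),
$$\|\nabla(u-h)\|_2\le C\omega(r)M(r)+Cr^{\frac n2+1}\|g\|_\infty.$$
Combining this with (2.3) and taking the supremum over $y$ gives
$$M(\rho)\le C\big[(\rho/r)^{\frac n2-1+\beta}+\omega(r)\big]M(r)+Cr^{\frac n2+1}\|g\|_\infty .$$
We have $\omega(r)\to0$ and $M(r)\le\|\nabla u\|_2\le C\|g\|_\infty$. The standard iteration lemma therefore yields $M(\rho)\le C\rho^{n/2-1+\alpha}\|g\|_\infty$, and Morrey's lemma gives the Hölder bound.

Finally, for $\zeta\in C_c^\infty(\Omega)$,
$$L(\zeta u)=\zeta g+uL\zeta-2\nabla\zeta\cdot\nabla u-\int\delta_z\zeta\,\delta_zu\,d\nu(z)\in L^2(\mathbb R^n).$$
The Fourier symbol of $L$ is at least that of $-\Delta$, so $\zeta u\in H^2(\mathbb R^n)$. ∎

Flatness implies that the continuous representative of $u$ vanishes at every point outside $\Omega$.

We now introduce functionals that involve neither $f$ nor $\nu$. With $w=x\cdot\nabla u$, put
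$$\begin{aligned}
\mathcal A(u;\eta)&=\int w^2|\nabla\eta|^2+2w\,\nabla u\cdot\nabla(\eta^2)-|\nabla u|^2\big((n-2)\eta^2+x\cdot\nabla(\eta^2)\big),\\
\mathcal B(u;\eta,\varphi)&=\int 2w\,\nabla\eta\cdot\nabla\varphi+w\varphi\,\Delta\eta+2\nabla u\cdot\nabla(\eta\varphi),\\
\mathcal S(u;\eta,\varphi)&=\mathcal A(u;\eta)-2\mathcal B(u;\eta,\varphi)+\int|\nabla\varphi|^2,\\
\mathcal P(u;\zeta)&=\int2\,\partial_nu\,\nabla u\cdot\nabla\zeta-|\nabla u|^2\partial_n\zeta .
\end{aligned}$$

**Proposition 5.** *Let $f\in C^1([0,\infty))$ be nonnegative and nondecreasing. Let $0\le u\in H^1_0(\Omega)\cap H^2_{\rm loc}(\Omega)$ be a bounded stable solution of $Lu=f(u)$, and assume $D\ge1$. For $\eta,\varphi,\zeta\in C_c^\infty(\Omega)$,*
$$\mathcal S(u;\eta,\varphi)\ge-C\omega(1)\big(1+M(1)\big)^2,\tag{2.4}$$
$$|\mathcal P(u;\zeta)|\le2\int uf(u)|\partial_n\zeta|+C\omega(1)M(1)^2.\tag{2.5}$$
*Here $C$ depends only on $n,\eta,\varphi,\zeta$.*

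*Proof.* Write $M=M(1)$ and $\ell(z)=\min(|z|,1)\min(|z|,2D)$. Then $\int\ell\,d\nu=\omega(1)$ and $\min(|z|,1)^2\le\ell(z)$.

Let $X=\eta x$ and $\xi=X\cdot\nabla u\in H_0^1(\Omega)$. Stability and $f'\ge0$ give
$$0\le Q(\xi-\varphi,\xi-\varphi)\le Q(\xi,\xi-2\varphi)+\int|\nabla\varphi|^2+C\omega(1).\tag{2.6}$$
Let $u^\varepsilon\in C_c^\infty(\mathbb R^n)$ be a mollification of $u$. Then $X\cdot\nabla u^\varepsilon\to\xi$ in $H^1$. Near $\operatorname{supp}X$, the function $Lu^\varepsilon$ is the mollification of $f(u)$, so $X\cdot\nabla Lu^\varepsilon\to f'(u)\xi$ in $L^2$. Thus
$$Q(\xi,\xi-2\varphi)=\lim_{\varepsilon\to0}\int\big([L,X\cdot\nabla]u^\varepsilon\big)\,(X\cdot\nabla u^\varepsilon-2\varphi).$$
Mollification preserves (2.1) and the bound $\|\nabla u\|_{L^2(B_1(y))}\le M$. In estimating this integral we may therefore write $u$ for $u^\varepsilon$.

*The local part.* We have
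$$[-\Delta,X\cdot\nabla]u=-2\nabla\eta\cdot\nabla w-w\Delta\eta-2\eta\Delta u.$$
Its integral against $\varphi$ is $\mathcal B(u;\eta,\varphi)$. Its integral against $\eta w$ is $\int w^2|\nabla\eta|^2+2\nabla u\cdot\nabla(\eta^2w)$. This equals $\mathcal A(u;\eta)$, because $2\nabla u\cdot\nabla w=2|\nabla u|^2+x\cdot\nabla|\nabla u|^2$.

*The nonlocal part.* Fix $z$ and put $Y=\delta_zX$ and $h=\delta_zu$. Then $\|Y\|_{C^1}\le C\min(|z|,1)$, and $\operatorname{supp}Y$ is covered by a number of unit balls that is independent of $z$. Since $N=\frac12\int\delta_{-z}\delta_z\,d\nu$, a change of variables gives
$$\int\big([N,X\cdot\nabla]u\big)\psi=\frac12\int I_z(\psi)\,d\nu(z),\qquad I_z(\psi)=\int(Y\cdot\nabla u)\,\delta_z\psi-(Y\cdot\nabla h)\,\psi .$$
For $\psi=\varphi$, integration by parts and (2.1) give
$$|I_z(\varphi)|=\Big|\int(Y\cdot\nabla u)\,\delta_z\varphi+h\operatorname{div}(\varphi Y)\Big|\le C\ell(z)M.$$
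For $\psi=X\cdot\nabla u$ we have $\delta_z\psi=Y\cdot\nabla u(\cdot+z)+X\cdot\nabla h$. The terms of $I_z(\psi)$ containing $\nabla h$ add up to $\sum_{i,j}W_{ij}\,\partial_ih\,\partial_ju$, where $W_{ij}=X_iY_j-X_jY_i$. As $W$ is antisymmetric, integrating by parts produces no second derivatives of $u$:
$$I_z(X\cdot\nabla u)=\int(Y\cdot\nabla u)\big(Y\cdot\nabla u(\cdot+z)\big)-\sum_{i,j}\int h\,\partial_iW_{ij}\,\partial_ju.\tag{2.7}$$
Hence $|I_z(X\cdot\nabla u)|\le C\ell(z)M^2$. Integrating in $z$ and using (2.6) proves (2.4).

For (2.5), take $X=\zeta e_n$ and test the equation with $X\cdot\nabla u$. With $F(t)=\int_0^tf$ we obtain
$$\tfrac12\mathcal P(u;\zeta)+\mathcal J(u,X\cdot\nabla u)=-\int F(u)\,\partial_n\zeta .$$
Monotonicity gives $0\le F(u)\le uf(u)$. After mollifying as before,
$$\int h\,\delta_z(X\cdot\nabla u)=\int h\,Y\cdot\nabla u(\cdot+z)-\tfrac12h^2\operatorname{div}X .$$
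Use the right side for $|z|\le1$ and the left side for $|z|>1$. In both cases (2.1) gives the bound $C\ell(z)M^2$, and (2.5) follows. ∎

## 3. A Liouville theorem

In Sections 3 and 4, $2\le n\le9$ and $\alpha=1-n/10$. We write $[v]_\alpha$ for the Hölder seminorm on $\mathbb R^n$.

**Proposition 6.** *Let $U=\mathbb R^n$ or $U=\mathbb R^n_+=\{x_n>0\}$. Let $v\in H^1_{\rm loc}(\mathbb R^n)$ satisfy $[v]_\alpha\le1$ and the following conditions.*

*(a) $\mu:=-\Delta v$ is a nonnegative measure in $U$.*

*(b) $\mathcal S(v(\cdot+y);\eta,\varphi)\ge0$ for all $y\in\mathbb R^n$ and all $\eta,\varphi\in C_c^\infty(U-y)$.*

*If $U=\mathbb R^n_+$, assume also:*

*(c) $v\ge0$, $v=0$ outside $U$, and $\mu$ has a bounded density in some strip $\{0<x_n<2\rho\}$.*

*(d) $|\mathcal P(v;\zeta)|\le2\int v|\partial_n\zeta|\,d\mu$ for all $\zeta\in C_c^\infty(U)$.*

*Then $v$ is constant.*

*Proof.* In the half-space case $0\le v\le x_n^\alpha$ in $U$. By (c) and the $W^{2,p}$ estimates for the Laplacian, $v$ is bounded in $C^{1,3/4}(\{0\le x_n\le\rho\})$.

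We use the cutoff $\chi_\sigma=\chi(x_n/\sigma)$, where $\chi$ is smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.

**Step 1: energy growth.** We claim that
$$E(R):=\int_{B_R}|\nabla v|^2\le CR^{n-2+2\alpha}\qquad(R\ge1).\tag{3.1}$$
Let $\zeta\in C_c^\infty(B_{2R})$ be a standard cutoff equal to $1$ on $B_R$. If $U=\mathbb R^n$, testing (a) with $(\sup_{B_{2R}}v-v)\zeta^2$ gives (3.1).

Let $U=\mathbb R^n_+$ and put $m(R)=\mu(B_R\cap U)$. Testing with $v\zeta^2$ gives
$$E(R)\le CR^\alpha m(2R)+CR^{n-2+2\alpha}.\tag{3.2}$$
Green's formula gives
$$m(R)\le\int_{\partial U}\zeta\,\partial_nv-\int_Uv\Delta\zeta\le\int_{\partial U}\zeta\,\partial_nv+CR^{n-2+\alpha}.\tag{3.3}$$

As in [7], we control the normal derivative by a Pohozaev argument. Apply (d) to $\zeta\chi_\sigma$ and let $\sigma\to0$. On the left, the terms containing $\partial_n\chi_\sigma$ tend to $\int_{\partial U}\zeta(\partial_nv)^2$. On the right they are $O(\sigma)$, by (c). Therefore
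$$\int_{\partial U}\zeta\,(\partial_nv)^2\le CR^{-1}\big(E(2R)+R^\alpha m(2R)\big).\tag{3.4}$$

Put $\Theta(R)=1+R^{2-n-\alpha}m(R)$. By (3.2), the right side of (3.4) is at most $CR^{n-3+2\alpha}\Theta(4R)$. Then (3.3) and the Cauchy–Schwarz inequality give
$$\Theta(R)\le C_0\,\Theta(4R)^{1/2}$$
with $C_0\geq 1$ independent of $R$. Since $\partial_nv$ is bounded on $\partial U$, (3.3) also gives $\Theta(R)\le CR$. Hence
$$\Theta(R)\le C_0^2\,\Theta(4^jR)^{2^{-j}}\longrightarrow C_0^2\qquad(j\to\infty).$$
Now (3.2) proves (3.1).

**Step 2: the test functions.** If $U=\mathbb R^n$, move the origin to a Lebesgue point of $|\nabla v|^2$ and set $\psi=v-\bar v$, where $\bar v(x)$ is the mean of $v$ over $\partial B_{|x|}$. If $U=\mathbb R^n_+$, set $\psi=v$. In both cases $E(r)\le Cr^n$ for $r\le1$.

Fix $\beta\in(\alpha,1)$ and put $b=\frac{n-2}2+\beta$. Write $\dot g=x\cdot\nabla g$, let $\nabla_\theta$ be the gradient on the unit sphere, and set $\langle g\rangle=\int_Ug\,|x|^{-n-2\beta}dx$. Define
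$$P=\langle\dot v^2\rangle,\qquad T=\langle\dot\psi^2\rangle,\qquad S=\langle|\nabla_\theta v|^2\rangle,\qquad Z=\langle\psi^2\rangle .$$
Summing the two bounds for $E$ over dyadic annuli shows that $P$ and $S$ are finite.

The first nonzero eigenvalue of the sphere and the first Dirichlet eigenvalue of the hemisphere both equal $n-1$. Together with orthogonality on spheres and one radial integration by parts, this gives
$$S\ge(n-1)Z,\qquad\langle\dot v\dot\psi\rangle=T\le P,\qquad\langle\dot v\psi\rangle=\langle\dot\psi\psi\rangle=\beta Z.\tag{3.5}$$

By (b) and density,
$$\mathcal S(v;\eta,\beta\eta\psi)\ge0\tag{3.6}$$
for all $\eta\in C_c^\infty(U\setminus\{0\})$. We extend (3.6) in two stages, with all integrals taken over $U$.

First let $U=\mathbb R^n_+$ and $\eta\in C_c^\infty(\mathbb R^n\setminus\{0\})$, and apply (3.6) to $\eta\chi_\sigma$. Both $\dot v$ and $\psi$ vanish on $\partial U$. So $|\dot v|+|\psi|\le C\sigma^{3/4}$ on $\operatorname{supp}\eta\cap\{0<x_n<\sigma\}$, a set of measure $O(\sigma)$. In the integrand, each differentiation of $\chi_\sigma$ comes with a factor $\dot v$ or $\psi$. The only exception is $x\cdot\nabla\chi_\sigma$, which is bounded. The integrand is thus $O(\sigma^{-1/2})$ on that set, and letting $\sigma\to0$ gives (3.6) for $\eta$.

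Second, in both cases, multiply $|x|^{-b}$ by standard radial cutoffs at $0$ and at infinity. The resulting integrands are dominated by the integrable function
$$C|x|^{-2b}\big(|\nabla v|^2+|\nabla\psi|^2+|x|^{-2}\psi^2\big).$$
So (3.6) holds for $\eta=|x|^{-b}$.

**Step 3: the computation.** For $\eta=|x|^{-b}$ we have $\dot\eta=-b\eta$ and $\Delta\eta=b(2\beta-b)|x|^{-2}\eta$. By (3.5),
$$\begin{aligned}
\mathcal A(v;\eta)&=(b^2-4b+2\beta)P+2\beta S,\\
\mathcal B(v;\eta,\eta\psi)&=2(1-b)T+\beta b(b+2\beta-4)Z+2S,\\
\int_U|\nabla(\eta\psi)|^2&=T+b(b-2\beta)Z+S.
\end{aligned}$$
Since $b+4\beta-4=5(\beta-\alpha)$, inequality (3.6) becomes
$$\begin{aligned}
0\le{}&(b^2-4b+2\beta)\,(P-T)\\
&+\big[5b(\beta-\alpha)-\beta(2-\beta)\big]\,(T-\beta^2Z)\\
&-\beta(2-\beta)\,\big(S-\beta(n-2+\beta)Z\big).
\end{aligned}\tag{3.7}$$

The last factor in each line is nonnegative. Indeed $P\ge T$, and $T-\beta^2Z=\langle(\dot\psi-\beta\psi)^2\rangle$, and $\beta(n-2+\beta)<n-1$.

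At $\beta=\alpha$ we have $b=2n/5$, and the three coefficients are
$$2\alpha(1-4n/5),\qquad-\alpha(2-\alpha),\qquad-\alpha(2-\alpha).$$
They are negative, and they stay negative for $\beta$ slightly larger than $\alpha$. For such $\beta$, all three factors in (3.7) vanish. The third gives $S=Z=0$, the second then gives $T=0$, and the first gives $P=0$. So $v$ is constant. ∎

## 4. Proof of Theorem 1

**Step 1: rescaling.** Suppose the theorem is false. Then for each large $k$ there are a $(1/k)$-flat set and a measure for which no constant works. Fix this pair. By Lemma 4, its bounded solutions lie in $C^\alpha(\mathbb R^n)\cap H^2_{\rm loc}(\Omega)$, and $\|u\|_\infty\le D^\alpha[u]_\alpha$. Hence there are stable solutions with $[u]_\alpha=1$ and $\|u\|_1$ arbitrarily small.

For such a solution choose $p\ne q$ with $u(p)-u(q)\ge\frac12r^\alpha$, where $r=|p-q|$. Then $u(p)\ge\frac12r^\alpha$, so $\|u\|_1\ge c(n)r^{n+\alpha}$. Thus $r$ can be made as small as we wish.

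Set $u_k(x)=r^{-\alpha}u(p+rx)$, and denote the rescaled data by $\Omega_k,\nu_k,f_k,\omega_k$. Taking $r$ small enough, we arrange that

- $[u_k]_\alpha=1$, $u_k(0)\geq\frac12$, and $\operatorname{osc}_{\overline B_1}u_k\ge\frac12$;
- $\omega_k(1)\le1/k$ and $\operatorname{diam}\Omega_k\ge1$;
- $\Omega_k$ is $(1/k)$-flat with $R_0\ge k$.

Let $M_k=\sup_y\|\nabla u_k\|_{L^2(B_1(y))}$, which is finite. From now on, constants are independent of $k$.

**Step 2: absorption.** Fix $\rho$ with $(4\rho)^\alpha=\frac14$. Then $u_k\ge\frac14$ on $B_{4\rho}$, so this ball lies in $\Omega_k$. Test the equation with a nonnegative cutoff supported there. Monotonicity of $f_k$ and (2.2) give
$$f_k(1/4)\le CM_k.\tag{4.1}$$

Given $y\in\mathbb R^n$, let $\zeta\in C_c^\infty(B_{2\rho}(y))$ be a standard cutoff equal to $1$ on $B_\rho(y)$. Test the equation with $\varphi=(u_k-c)\zeta$, where $c$ is chosen as follows.

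- If $B_{2\rho}(y)\subset\Omega_k$, take $c=\sup_{B_{2\rho}(y)}u_k$. Then $f_k(u_k)\varphi\le0$.
- Otherwise $u_k\le\frac14$ on $B_{2\rho}(y)$, and we take $c=0$. Then $f_k(u_k)\varphi\le CM_k$ by (4.1).

In both cases $\varphi\in H^1_0(\Omega_k)$, $|u_k-c|\le\frac14$ on the ball, and $\|\nabla\varphi\|_2\le C(1+M_k)$. By (2.2),
$$\int_{B_\rho(y)}|\nabla u_k|^2\le CM_k+\frac Ck M_k(1+M_k).$$
Cover unit balls by balls of radius $\rho$ and take the supremum over centres. The same bound then holds for $M_k^2$. For large $k$ we conclude that
$$M_k\le C,\qquad f_k(1/4)\le C.\tag{4.2}$$

**Step 3: the limit.** After passing to a subsequence, one of two cases occurs.

If $\operatorname{dist}(0,\partial\Omega_k)\to\infty$, let $U=\mathbb R^n$.

Otherwise these distances are bounded. Move the origin to a nearest boundary point and apply flatness at radius $\sqrt k$. After a rotation,
$$B_{\sqrt k}\cap\{x_n>k^{-1/2}\}\subset B_{\sqrt k}\cap\Omega_k\subset\{x_n>-k^{-1/2}\}.$$
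In this case let $U=\mathbb R^n_+$, and note that now $u_k(0)=0$.

In both cases each compact subset of $U$ eventually lies in $\Omega_k$. Along a subsequence, $v_k=u_k-u_k(0)$ converges to a function $v$, locally uniformly and weakly in $H^1_{\rm loc}(\mathbb R^n)$. We have $[v]_\alpha\le1$. Moreover $v$ is nonconstant, since $v_k$ has oscillation at least $\frac12$ on a fixed ball.

We check the hypotheses of Proposition 6. Note that $\omega_k(R)\le R\,\omega_k(1)$ for $R\ge1$. By (2.2) and (4.2), $\mathcal J_k(u_k,\varphi_k)\to0$ whenever the $\varphi_k$ are bounded in $H^1$ and supported in a fixed ball. So the nonnegative measures $\mu_k=f_k(u_k)\,dx$ are locally bounded in $U$ and converge weakly to $\mu=-\Delta v$. This is (a).

Next, test the equation with $\zeta(v_k-v)$, where $\zeta\in C_c^\infty(U)$. Uniform convergence and the local bound on $\mu_k$ give $\int\zeta\,\nabla v_k\cdot\nabla(v_k-v)\to0$. Hence $v_k\to v$ strongly in $H^1_{\rm loc}(U)$. We can therefore pass to the limit in (2.4), applied to any fixed translate of $u_k$. This gives (b).

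If $U=\mathbb R^n_+$, then $v\ge0$, $v=0$ outside $U$, and $v\le x_n^\alpha$ in $U$. On each compact subset of $\{0<x_n<2\rho\}$ we eventually have $u_k\le\frac14$, so $f_k(u_k)\le C$ there by (4.2). This gives (c). Passing to the limit in (2.5) gives (d).

By Proposition 6, $v$ is constant, a contradiction. ∎

## 5. Proof of Theorem 2

The first two steps adapt standard arguments. They are valid in every dimension, provided Lemma 4 applies to $\Omega$.

**Minimal solutions.** Extend $f$ to a positive nondecreasing $C^1$ function on $\mathbb R$. Let $G:H^{-1}(\Omega)\to H_0^1(\Omega)$ be the inverse of $L$. It preserves order, because $\mathcal E(\xi_+,\xi_+)\le\mathcal E(\xi,\xi_+)$. By Lemma 4 it preserves boundedness.

Put $\mathcal Tw=\lambda Gf(w)$. Suppose a bounded $\bar u\ge0$ satisfies $\mathcal T\bar u\le\bar u$. Then the iterates $\mathcal T^j0$ increase to a solution $u_\lambda\le\bar u$, which is the minimal solution. For small $\lambda$ we can take $\bar u=G1$. We can also take any bounded solution with a larger parameter. So $\lambda^*>0$, and $u_\lambda$ exists and is nondecreasing in $\lambda\in(0,\lambda^*)$.

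For $\zeta\in C_c^\infty(\Omega)$, test the equation with $\zeta^2/V$, where $V=1+u_\lambda$. The pointwise Picone inequalities
$$\nabla V\cdot\nabla(\zeta^2/V)\le|\nabla\zeta|^2,\qquad\delta_zV\,\delta_z(\zeta^2/V)\le(\delta_z\zeta)^2$$
give
$$\lambda\int\frac{f(u_\lambda)}{1+u_\lambda}\,\zeta^2\le\mathcal E(\zeta,\zeta).\tag{5.1}$$
Since $\inf_{t\ge0}f(t)/(1+t)>0$, it follows that $\lambda^*<\infty$.

**Stability.** Let $F'=f$ and $I(w)=\frac12\mathcal E(w,w)-\lambda\int_\Omega F(w)$. For bounded $w\in H_0^1(\Omega)$, the function $\mathcal Tw$ minimizes
$$h\mapsto\tfrac12\mathcal E(h,h)-\lambda\int_\Omega\big(F(w)+f(w)(h-w)\big).$$
Since $F$ is convex, this functional lies above $I$, and it agrees with $I$ at $w$. Thus $I(\mathcal Tw)\le I(w)$.

If also $w\le u_\lambda$, then $\mathcal T^j0\le\mathcal T^{j+1}w\le u_\lambda$. So $\mathcal T^jw\to u_\lambda$ pointwise and boundedly, and hence in $H^1_0(\Omega)$. Therefore $I(u_\lambda)\le I(w)$.

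Take $w=u_\lambda-t|\xi|$ with $\xi\in C_c^\infty(\Omega)$, and let $t\downarrow0$. We obtain $0\le Q(|\xi|,|\xi|)\le Q(\xi,\xi)$, where $Q$ is formed with the nonlinearity $\lambda f$. So $u_\lambda$ is stable.

**The uniform bound.** Let $C_1$ be the constant in Theorem 1. Choose a compact $K\subset\Omega$ with $|\Omega\setminus K|\le1/(4C_1)$. By (5.1) and superlinearity, there is $t_0$ such that
$$|K\cap\{u_\lambda>t_0\}|\le\frac1{4C_1}\qquad\text{for all }\lambda\in[\lambda^*/2,\lambda^*).$$
Then
$$\|u_\lambda\|_1\le t_0|\Omega|+\frac{\|u_\lambda\|_\infty}{2C_1}\le t_0|\Omega|+\frac12\|u_\lambda\|_1 .$$
Hence $\|u_\lambda\|_{C^\alpha(\mathbb R^n)}\le2C_1t_0|\Omega|$. Letting $\lambda\uparrow\lambda^*$ in $u_\lambda=\lambda Gf(u_\lambda)$ completes the proof. ∎

## 6. Proof of Theorem 3

Rescale $B_R$ to $B_1$. The operator becomes $L=-\Delta+\varepsilon(-\Delta)^s$, with $\varepsilon=R^\gamma$ and $\gamma=2-2s$. We construct an unbounded solution $w$ of $Lw=2(n-2)|x|^{-2}$ and read off $f$ from it. Constants depend only on $n$ and $s$.

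**Step 1: reduction to an integral equation.** Let $\mathcal J_s$ be the form of $(-\Delta)^s$. For $t\ne0$ set
$$k(t)=\frac{\mathcal J_s(\mathbf 1_{B_1},\mathbf 1_{B_{e^t}})}{|S^{n-1}|}=\frac{c_{n,s}}{|S^{n-1}|}\int_{|x|<\min(1,e^t)}\int_{|y|>\max(1,e^t)}\frac{dy\,dx}{|x-y|^{n+2s}}.$$
For $|x|<a$, the integral $\int_{|y|>a}|x-y|^{-n-2s}dy$ is comparable to $(a-|x|)^{-2s}$. Hence
$$k(t)\asymp\int_{|t|}^2h^{-2s}dh\quad(0<|t|\le1),\qquad k(t)\le Ce^{-2s|t|}\quad(|t|\ge1).$$
In particular $k\in L^1(\mathbb R)$, and for $t>0$,
$$(k*k)(t)\le2\|k\|_1\sup_{|\tau|\ge t/2}k(\tau)\le C(1+k(t)).\tag{6.1}$$

For a bounded function $p$ on $[0,\infty)$ define
$$w_p=\int_0^\infty p(t)\mathbf 1_{B_{e^{-t}}}\,dt\in H_0^1(B_1),\qquad Kp(t)=e^{-\gamma t}\int_0^\infty k(t-\tau)p(\tau)\,d\tau .$$
Polar coordinates, scaling and Fubini's theorem give, for bounded $p$ and $q$,
$$\mathcal E(w_p,w_q)-\int\frac{2(n-2)}{|x|^2}\,w_q=|S^{n-1}|\int_0^\infty(p+\varepsilon Kp-2)\,q\,e^{-(n-2)t}dt.$$
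Every radial test function has the form $w_q$, and radial test functions suffice by rotation invariance. So $Lw_p=2(n-2)|x|^{-2}$ in $B_1$ provided that
$$p+\varepsilon Kp=2.\tag{6.2}$$

**Step 2: solving (6.2).** Let $\mathcal X$ be the Banach space of locally absolutely continuous functions on $[0,\infty)$ with finite norm $\|p\|_\infty+\|p'/(1+k)\|_\infty$. We have
$$(Kp)'=-\gamma Kp+p(0)e^{-\gamma t}k+K(p').\tag{6.3}$$
By (6.1), $K$ is bounded on $\mathcal X$. For small $\varepsilon$, a Neumann series therefore solves (6.2), with $\|p-2\|_{\mathcal X}\le C\varepsilon$. In particular $1\le p\le3$, and (6.2) gives
$$|p(t)-2|\le C\varepsilon e^{-\gamma t}.\tag{6.4}$$
By (6.1) we also have $|K(p')|\le C\varepsilon e^{-\gamma t}(1+k)$. Differentiating (6.2) and using (6.3),
$$p'\le C\varepsilon+\varepsilon\big(C\varepsilon-p(0)\big)e^{-\gamma t}k\le C\varepsilon<2p.\tag{6.5}$$

**Step 3: the nonlinearity.** Let $w=w_p$ and $W(t)=\int_0^tp$. Then $w(x)=W(\log(1/|x|))$ in $B_1$, so $w$ is unbounded. Define $f$ on $[0,\infty)$ by
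$$f(W(t))=2(n-2)e^{2t}.$$
Then $Lw=f(w)$. The derivative $f'(W(t))=4(n-2)e^{2t}/p(t)$ is positive and continuous, and it is increasing by (6.5). Since $W(t)\le3t$, the function $f$ is superlinear. So $f$ is convex and satisfies (1.2). By (6.4),
$$f'(w)\le2(n-2)|x|^{-2}+C\varepsilon|x|^{-2s}.$$

Put $a=(n-2)/2$. The positive function $\Phi=|x|^{-a}(2-|x|^\gamma)$ satisfies
$$-\Delta\Phi\ge\Big(a^2|x|^{-2}+\frac{\gamma^2}2|x|^{-2s}\Big)\Phi\qquad\text{in }B_1\setminus\{0\}.$$
Picone's inequality and density then give the improved Hardy inequality
$$\int|\nabla\xi|^2\ge\int\Big(a^2|x|^{-2}+\frac{\gamma^2}2|x|^{-2s}\Big)\xi^2,\qquad \xi\in H^1_0(B_1).$$
As $n\ge10$, we have $a^2\ge2(n-2)$. So for small $\varepsilon$,
$$\int f'(w)\xi^2+\frac{\gamma^2}4\int\xi^2\le\mathcal E(\xi,\xi)\qquad\text{for all }\xi\in H_0^1(B_1).\tag{6.6}$$

**Step 4: $u^*$ is unbounded.** We use a comparison argument in the spirit of Brezis and Vázquez [3]. Suppose $u^*$ is bounded. Then it solves (1.1) with $\lambda=\lambda^*$.

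If $\lambda^*\ge1$, take $\xi=(w-u^*)_+$. Convexity gives
$$\mathcal E(\xi,\xi)\le\mathcal E(w-u^*,\xi)\le\int\big(f(w)-f(u^*)\big)\xi\le\int f'(w)\xi^2 .$$
By (6.6), $\xi=0$. This is impossible, since $w$ is unbounded.

If $\lambda^*<1$, the monotone iteration gives $u^*\le w$, so $\lambda^*f'(u^*)\le f'(w)$. By (6.6), the map $h\mapsto h-\lambda^*G(f'(u^*)h)$ is injective on $C(\overline B_1)$. By Lemma 4 it is a compact perturbation of the identity, so it is invertible. The implicit function theorem, applied to $u-\lambda Gf(u)=0$, now gives bounded solutions for some $\lambda>\lambda^*$. This contradicts the definition of $\lambda^*$. ∎
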